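\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{theoA}{Theorem}
\renewcommand{\thetheoA}{\Alph{theoA}}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}

\newcommand{\ch}{{\mathcal H}}
\newcommand{\ci}{{\mathcal I}}
\newcommand{\cl}{{\mathcal L}}
\newcommand{\cm}{{\mathcal M}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\N}{{\mathbb N}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\ind}{{\bf 1}}
\newcommand{\Leb}{{\rm Leb}}
\newcommand{\dist}{{\rm dist}}
\newcommand{\ep}{\varepsilon}
\newcommand{\expp}[1]{\mathrm{e}^{#1}}

\title[The support of super-Brownian motion at all times]{Exact Hausdorff
measure of the support of super-Brownian motion at all times and
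application to its Markov property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
At a fixed time, a super-Brownian motion in dimension $d\geq 2$ is known
to be a constant multiple of a Hausdorff measure restricted to its closed
support. We prove that a.s.\ this identity holds at all positive times
simultaneously. The earlier all-time bounds of Perkins (1989) lose a
multiplicative constant if $d\geq 3$ and do not identify the gauge if
$d=2$. We deduce that the support of the planar super-Brownian motion is a
strong Markov process. We also prove that for $d\geq 4$ the support is
totally disconnected at all times. Our main tool is the Poisson
description of the ordered genealogy of the individuals alive at a given
time, in the form used by Abraham and Delmas (2016).
\end{abstract}

\maketitle

\section{Introduction}

Super-Brownian motion is the scaling limit of a critical branching
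population whose individuals move independently in $\R^d$. It is a
continuous strong Markov process $X=(X_t,t\geq 0)$ with values in the
finite measures on $\R^d$. For the branching mechanism $\beta\lambda^2$,
with $\beta>0$, and a deterministic initial measure $X_0$, its law is
given by $\E[\expp{-X_t(f)}]=\expp{-X_0(u_t)}$, where $f\geq 0$ is bounded
and measurable, $(P_t,t\geq 0)$ is the Brownian semi-group and:
\begin{equation}\label{eq:u}
u_t+\beta\int_0^t P_{t-s}(u_s^2)\,ds=P_tf.
\end{equation}
We assume throughout that $d\geq 2$. The closed support $S_t$ of $X_t$ is
then a compact Lebesgue-null set for $t>0$. Let $\ch$ be the Hausdorff
measure whose gauge is given, for small $r$, by:
\begin{equation}\label{eq:h}
h(r)=\begin{cases}
r^2\log(1/r)\log\log\log(1/r) & \text{if } d=2,\\
r^2\log\log(1/r) & \text{if } d\geq 3.
\end{cases}
\end{equation}
Dawson and Perkins \cite{dp} for $d\geq 3$, and Le Gall and Perkins
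\cite{lp} for $d=2$, proved that there is a constant
$a_d\in(0,+\infty)$ such that, for each \emph{fixed} $t>0$, a.s.:
\begin{equation}\label{eq:main}
X_t=\beta a_d\,\ch(\cdot\cap S_t).
\end{equation}

It is natural to ask whether \eqref{eq:main} fails at some exceptional
times. For $d\geq 3$, Perkins \cite{p88,p89} showed that a.s., for all
$t>0$, the measure $X_t$ lies between two constant multiples of
$\ch(\cdot\cap S_t)$. For $d=2$, his upper and lower all-time bounds
involve two different gauges, neither of which is $h$. These results are
presented in \cite[Section III.3]{p02}, and to our knowledge they have not
been improved. An all-level identity is known for the level sets of linear
Brownian motion, see Perkins \cite{p81}, and for those of the Brownian
tree, see Duhalde \cite{du}. The latter is the non-spatial analogue of our
question, and its proof uses that two balls of a level set are nested or
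disjoint. Our first result, proved in Sections \ref{sec:density} and
\ref{sec:plane}, shows that there is no exceptional time.

\begin{theoA}\label{theoA}
Let $d\geq 2$. Almost surely, for all $t>0$ and all Borel sets
$A\subset\R^d$, we have:
\[
X_t(A)=\beta a_d\,\ch(A\cap S_t).
\]
\end{theoA}

By \eqref{eq:main}, the set-valued process $S=(S_t,t>0)$ is Markov. To get
the strong Markov property one has to recover the measure from its support
at stopping times. Perkins \cite{p94} did so for $d\geq 3$ by other means.
Theorem \ref{theoA} settles the planar case.

\begin{theoA}\label{theoB}
Let $d\geq 2$. There is a Borel map $\Phi$ from the compact subsets of
$\R^d$ to the finite measures such that a.s.\ $X_t=\Phi(S_t)$ for all
$t>0$. The process $S$ is strong Markov.
\end{theoA}

Exceptional times can also be looked for in the topology of the support.
For $d\geq 4$ and fixed $t>0$, the set $S_t$ is a.s.\ totally
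disconnected, see Abraham \cite{ab} and \cite[Section III.6]{p02}. The
reason is that two independent super-Brownian motions have disjoint
supports at a fixed time. For $d\geq 6$ their supports are disjoint at all
positive times, but for $d=4$ and $d=5$ they can collide, see Barlow,
Evans and Perkins \cite{bep}. We prove in Section \ref{sec:td} that these
collisions never create a continuum.

\begin{theoA}\label{theoC}
Let $d\geq 4$. Almost surely, $S_t$ is totally disconnected for all $t>0$.
\end{theoA}

Total disconnectedness for $d=2$ or $d=3$ is an open question even at a
fixed time, see Tribe \cite{tr} and Perkins and S\'enizergues \cite{ps}.
We do not address it, and we do not compute $a_d$.
\medskip

The proofs rely on the ancestral process of Popovic \cite{po} and Aldous
and Popovic \cite{ap}. It places the individuals alive at time $t$ on an
interval and codes their genealogy by a Poisson point measure. Abraham and
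Delmas \cite{ad} showed how to take advantage of this order: once the
interval is cut into pieces, the pieces carry independent parts of the
tree. They used this to simulate the genealogy of a sample and to compare
its length with that of the tree cut shortly before time $t$. To study
$X_t$ down to a spatial scale $\ep$, we cut the ancestral process at two
depths.

The first depth, $\delta$, is a negative power of $\log(1/\ep)$. It gives
about $1/\delta$ independent families, and sums over these families are
concentrated up to an error probability $\exp(-\delta^{-1/4})$. This is
smaller than any power of $\ep$, whereas only polynomially many times can
be distinguished at scale $\ep$. Along a very sparse sequence of scales,
this reduces the value of the upper density of $X_t$, for all $t$ at once,
to the convergence of a deterministic series. The terms of the series need
not be estimated, and so no constant is lost.

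The second depth is close to $\ep^2$. We charge each location to the
leftmost sub-family which comes close to it. Being leftmost is a condition
on the relatives to the left. Given the ancestral line, the relatives to
the right are therefore still Poisson. This allows us to control the
points of the support with zero density when $d=2$, and the near
collisions when $d\geq 4$.

Several other ingredients are borrowed. Interpolation between the points
of a fine time grid is the method of \cite{p81,p88,p89}. Lemma
\ref{lem:palm} is an ordered version of the Palm formula of \cite{dp}. The
use of the leftmost sub-family plays the role of the strong Markov
property of the Brownian snake at a hitting time in \cite{lp}, where
moment estimates similar to those in Lemma \ref{lem:tail} also appear.
\medskip

Section \ref{sec:not} collects the notations and the known results we use.
In Section \ref{sec:anc} we present the ancestral process and derive the
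concentration estimates. The upper density is studied in Section
\ref{sec:density}. Section \ref{sec:plane} treats the points of zero
density in the plane and completes the proofs of Theorems \ref{theoA} and
\ref{theoB}. Theorem \ref{theoC} is proved in Section \ref{sec:td}.

\section{Notations}\label{sec:not}

Replacing $X$ by $X/\beta$, we assume from now on that $\beta=1$. We write
$B(x,r)$ for the closed ball, $|U|$ for the diameter of $U$,
$U^r=\{x;\ \dist(x,U)\leq r\}$, $\Leb$ for the Lebesgue measure and
$p_s(x)=(2\pi s)^{-d/2}\expp{-|x|^2/2s}$. The letters $c$ and $C$ denote
positive finite constants which may change from line to line. They depend
only on $d$ and on the parameter $R$ of Section \ref{sec:sbm}.

\subsection{Hausdorff measure and upper density}

We set $h(0)=0$. We only use $h$ on a neighborhood of $0$ where it is
increasing and where $h(r)/r^2$ is decreasing and larger than $1$. There
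we have:
\begin{equation}\label{eq:doubling}
h(\lambda r)\leq\lambda^2h(r)\quad\text{for }\lambda\geq 1.
\end{equation}
Recall that $\ch(A)$ is the limit as $r\downarrow 0$ of the infimum of
$\sum_k h(|U_k|)$ over the countable coverings of $A$ by sets of diameter
at most $r$. The upper density of a finite measure $\nu$ at $x$ is:
\[
\Theta(\nu,x)=\lim_{r\downarrow 0}\ \sup\left\{\frac{\nu(U)}{h(|U|)};\
U\text{ compact},\ x\in U,\ 0<|U|\leq r\right\}.
\]
The next lemma is classical, see \cite{rt} and \cite[Section 2.10]{fe}. We
recall the argument because the constants matter here.

\begin{lem}\label{lem:RT}
Let $A$ be a Borel set and $a\in(0,+\infty)$. If
$\Theta(\nu,\cdot)\leq a$ on $A$, then $\nu(A)\leq a\ch(A)$. If
$\Theta(\nu,\cdot)\geq a$ on $A$, then $\nu(A)\geq a\ch(A)$.
\end{lem}

\begin{proof}
For the first claim, let $a'>a$. Let $A_k$ be the set of $x\in A$ such
that $\nu(U)\leq a'h(|U|)$ for all compact sets $U\ni x$ with
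$|U|\leq 1/k$. Then $\nu(A_k)\leq a'\ch(A)$, and $A_k$ increases to $A$.

For the second claim, let $0<a'<a$, let $r>0$ be small and let
$G\supset A$ be open. Consider the compact sets $U\subset G$ such that
$0<|U|\leq r$ and $\nu(U)>a'h(|U|)$. Every point of $A$ belongs to
arbitrarily small such sets. By Vitali's covering lemma, there is a
disjoint sequence $(U_k)$ of them such that, for all $n$, the set $A$ is
covered by the $U_k$ with $k\leq n$ and the $U_k^{2|U_k|}$ with $k>n$. We
have $\sum_k h(|U_k|)\leq\nu(G)/a'$, so $\sum_{k>n}h(5|U_k|)$ tends to $0$
by \eqref{eq:doubling}. Hence $a'\ch(A)\leq\nu(G)$, and we conclude by
outer regularity.
\end{proof}

\subsection{Super-Brownian motion}\label{sec:sbm}

We take $X$ to be built from the Brownian snake, see
\cite[Chapter IV]{lg}. The individuals are then ordered, and each of them
has an ancestral path. Set $w(\delta)=3\sqrt{\delta\log(1/\delta)}$.
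Besides the fixed-time identity \eqref{eq:main}, we use the following
results, each of which holds almost surely.

\begin{itemize}
\item[(F1)] (\cite{p89}.) If $d\geq 3$, then
$\ch(\cdot\cap S_t)\leq CX_t$ for all $t>0$.
\item[(F2)] (\cite{dip,dp}, see \cite[Section III.1]{p02}.) There is a
random $\delta_*>0$ such that, for all $t$ and all $\delta\leq\delta_*$,
the paths in the support of the historical process at time $t$ have
increments at most $w(\delta)$ over time intervals of length at most
$\delta$, and $S_{t+\delta}\subset(S_t)^{w(\delta)}$. Moreover
$\bigcup_{t\geq\eta}S_t$ is bounded for all $\eta>0$.
\item[(F3)] (\cite{bep}, see \cite[Section III.3]{p02}, where a sharper
bound is given.) For all $\eta>0$ there is a random $r_*>0$ such that
$X_t(B(x,r))\leq r^2\log^3(1/r)$ for all $t\geq\eta$, $x\in\R^d$ and
$r\leq r_*$.
\end{itemize}

Let $R\geq 3$ be an integer. Let $\cm_R$ be the set of measures $\mu$
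carried by $B(0,R)$ such that $\mu(1)\leq R$ and
$\mu(B(x,r))\leq Rr^2\log^3(1/r)$ for all $x$ and all $r\leq 1/2$.
Splitting $\R^d$ into cubes of diameter $\sqrt\delta$, we get for
$\mu\in\cm_R$ and $\delta\leq 1/4$:
\begin{equation}\label{eq:heat}
\sup_x\ \mu*p_\delta(x)\leq C\delta^{1-d/2}\log^3(1/\delta).
\end{equation}
The total mass of $X$ is a.s.\ bounded. So, by (F2) and (F3), the events
\[
\Omega_R=\{\delta_*\geq 1/R\text{ and }X_t\in\cm_R\text{ for all }
t\geq 1/R\}
\]
increase to an event of probability one. It is thus enough to prove our
almost sure statements on $\Omega_R$ and for $t\in I_R=[2/R,R]$.
\emph{From now on $R$ is fixed.}

Let $\cl$ be the set of $1$-Lipschitz functions which are bounded by $1$
and vanish outside $B(0,R+1)$. For a signed measure $\nu$, set
$\|\nu\|=\sup_{f\in\cl}|\nu(f)|$. If $\nu$ is carried by $B(0,R)$, and $f$
is bounded by $1$ and $\lambda$-Lipschitz with $\lambda\geq 1$, then
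multiplying $f$ by a cut-off function gives:
\begin{equation}\label{eq:lip}
|\nu(f)|\leq 2\lambda\|\nu\|.
\end{equation}

\section{Ancestral process}\label{sec:anc}

\subsection{Families}

We call \emph{depth} the time counted backwards from the present.

\begin{defi}\label{def:family}
Let $\sum_i\delta_{(u_i,\zeta_i)}$ be a Poisson point measure on
$(0,+\infty)^2$ with intensity $du\,\zeta^{-2}d\zeta$. For $\delta>0$, set
$E=\min\{u_i;\ \zeta_i>\delta\}$. The individuals are the points of
$[0,E)$, and the most recent common ancestor of $u<v$ lies at depth
$\max\{\zeta_i;\ u<u_i\leq v\}$. Root the resulting tree at depth
$\delta$, and run a Brownian motion along its branches, starting from
$y\in\R^d$ at the root. This ordered spatial tree is called a family of
age $\delta$ with ancestor $y$, and its law is denoted by $\Q_{y,\delta}$.
\end{defi}

We use the same letter $Y$ for a family and for the image of the Lebesgue
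measure on $[0,E)$ by the positions of the individuals. The mass $Y(1)=E$
is exponential with mean $\delta$, and:
\begin{equation}\label{eq:mean}
\Q_{y,\delta}[Y(f)]=\delta P_\delta f(y).
\end{equation}
The law $\Q_{0,\delta}$ is obtained from $\Q_{0,1}$ by multiplying masses
and depths by $\delta$ and positions by $\sqrt\delta$.

The following proposition is known. It is the cluster decomposition of
$X_t$, see \cite{dp} or \cite[Section III.1]{p02}, in which each cluster
is described by its ancestral process, see \cite{po,ap} and
\cite[Section 3]{ad} with $\theta=0$. In terms of the snake, $u$ is the
local time at level $t$ of the lifetime process, and the $\zeta_i$ are the
depths of its excursions below this level.

\begin{prop}\label{prop:cluster}
Let $0<\delta<t$. Grouped according to their ancestor at time $t-\delta$,
the individuals alive at time $t$ form finitely many families $(Y_i)$ of
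age $\delta$, and $X_t=\sum_iY_i$. Conditionally on $X_{t-\delta}$, these
families are the atoms of a Poisson point measure with intensity:
\[
\Pi=\delta^{-1}\int X_{t-\delta}(dy)\,\Q_{y,\delta}.
\]
The solution of \eqref{eq:u} is
$u_s(y)=s^{-1}\Q_{y,s}[1-\expp{-Y(f)}]$.
\end{prop}

\subsection{A family seen from one of its sub-families}\label{sec:palm}

Let $0<\sigma<\delta$. The atoms with $\zeta_i>\sigma$ cut a family $Y$ of
age $\delta$ into \emph{sub-families} $Y^1,\dots,Y^N$ of age $\sigma$,
numbered from left to right. Let $x^j$ be the position of the ancestor of
$Y^j$ at depth $\sigma$. Let $x^j+W^j(s)$ be the position of its ancestor
at depth $s\in[\sigma,\delta]$. The sub-trees branching off this ancestral
line are the \emph{left and right relatives} of $j$. A relative which
branches off at depth $s$ is viewed as a family of age $s$, and it is
translated by $-x^j$. We set $Y^{>j}=\sum_{k>j}Y^k$. Up to the
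translation, this is the sum of the right relatives.

\begin{lem}\label{lem:palm}
Let $G^j$ be the value of a non-negative measurable functional $G$ at
$x^j$, $W^j$ and the left and right relatives of $j$. We have:
\[
\Q_{y,\delta}\Big[\sum_{j=1}^NG^j\Big]=\frac\delta\sigma\,\E^*[G].
\]
Here, under $\P^*$, $W$ is a Brownian motion started from $0$ at time
$\sigma$ and $x=y-W(\delta)$. Conditionally on $W$, the left and the right
relatives form two independent Poisson point measures with intensity:
\[
\ind_{(\sigma,\delta)}(s)\,\frac{ds}{s}\,\Q_{W(s),s}(dY).
\]
\end{lem}

\begin{proof}
The successive values $\zeta_1,\zeta_2,\dots$ larger than $\sigma$ are
i.i.d.\ with $\P(\zeta_1>s)=\sigma/s$, and
$N=\min\{k;\ \zeta_k>\delta\}$. The pieces of the ancestral process
between them are independent of these values, and they code independent
trees of age $\sigma$. From the $j$-th piece one sees
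$(\zeta_{j-1},\dots,\zeta_1)$ on the left and
$(\zeta_j,\dots,\zeta_{N-1})$ on the right. Now
$\{j\leq N\}=\{\zeta_1,\dots,\zeta_{j-1}\leq\delta\}$. If we sum over $j$
and multiply by $\sigma/\delta=\P(\zeta_1>\delta)$, we therefore get the
law of two independent i.i.d.\ sequences, each stopped before its first
value larger than $\delta$.

On each side, the relatives branch off at the successive records of the
sequence. These records form a Poisson point measure whose intensity is
the hazard measure $ds/s$. The relative associated with a record $s$ is
coded by the ancestral process read from this record up to the next value
larger than $s$. Given the records, these pieces are independent and code
trees of age $s$. On the left side we also use that the law of such a tree
is invariant by reversal of the order. Finally, given the tree, the
displacements along distinct branches are independent Brownian motions,
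and $W$ is the time reversal of one of them.
\end{proof}

Given a constant $K$, we say that an integer $k$ such that
$[2^{-k-1},2^{-k}]\subset[\sigma,\delta]$ is \emph{good} for $W$ if
$|W(s)|\leq K2^{-k/2}$ for all $s\in[\sigma,2^{-k}]$.

\begin{lem}\label{lem:good}
One can choose $K$, depending only on $d$, so that the following holds.
For every set $J$ of $m$ such integers, the $\P^*$-probability that more
than $m/4$ of them are not good is at most $\expp{-m}$.
\end{lem}

\begin{proof}
Set $W=0$ on $[0,\sigma]$ and
$\chi_i=2^{i/2}\sup\{|W(s)-W(2^{-i-1})|;\ 2^{-i-1}\leq s\leq 2^{-i}\}$.
These variables are independent and $\E^*[\expp{4\chi_i}]\leq C$. We have:
\[
\sum_{k\in J}2^{k/2}\sup_{s\leq 2^{-k}}|W(s)|\leq\sum_i\alpha_i\chi_i,
\quad\text{with}\quad \alpha_i=\sum_{k\in J,\,k\leq i}2^{(k-i)/2}.
\]
Since $\alpha_i\leq 4$ and $\sum_i\alpha_i\leq 4m$, Jensen's inequality
gives $\E^*[\exp(\sum_i\alpha_i\chi_i)]\leq C^m$. The probability to be
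bounded is thus at most $C^m\expp{-Km/4}$.
\end{proof}

This value of $K$ is fixed from now on.

\subsection{Concentration and discretization of time}

In the next two lemmas, $0<\delta<t$ with $\delta\leq 1/4$, and
probabilities are conditional on $X_{t-\delta}$, which is assumed to
satisfy $X_{t-\delta}(1)\leq R$. We give to the families $Y_i$ of
Proposition \ref{prop:cluster} independent labels $v_i$, uniform on
$[0,1]$. Predictability refers to the filtration in which the families are
revealed by increasing label.

\begin{lem}\label{lem:conc}
Let $M(Y)$ be either $Y(1)$, or $\sigma N$ for some $\sigma\in(0,\delta)$.
Let $\xi(v,Y)$ be predictable with $|\xi(v,Y)|\leq M(Y)$. Then:
\[
\P\left(\Big|\sum_i\xi(v_i,Y_i)-\int_0^1dv\int\Pi(dY)\,\xi(v,Y)\Big|
>\delta^{1/4}\right)\leq 2\expp{2R}\exp(-\delta^{-1/4}).
\]
\end{lem}

\begin{proof}
As $\sigma N$ is the conditional expectation of $Y(1)$ given $N$, we have
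$\Q_{y,\delta}[M^k]\leq k!\,\delta^k$ in both cases. Let
$\lambda=\pm\delta^{-1/2}$. The variable
\[
\exp\Big(\lambda\sum_i\xi(v_i,Y_i)
-\iint(\expp{\lambda\xi}-1)\,dv\,d\Pi\Big)
\]
is the terminal value of a non-negative local martingale started from $1$,
so its mean is at most $1$. Furthermore:
\[
\iint(\expp{\lambda\xi}-1-\lambda\xi)\,dv\,d\Pi
\leq\frac R\delta\sum_{k\geq 2}\delta^{k/2}\leq 2R.
\]
Markov's inequality gives the result.
\end{proof}

Let $F$ be a measurable function on the finite measures with values in
$[0,1]$. We set $\kappa=1/(10d)$ and:
\begin{equation}\label{eq:Zq}
Z_t(dx)=\sum_iF(Y_i(x+\cdot))\,Y_i(dx),\qquad
q=\frac1\delta\,\Q_{0,\delta}\Big[\int F(Y(x+\cdot))\,Y(dx)\Big].
\end{equation}
Notice that $Z_t\leq X_t$ and $q\in[0,1]$.

\begin{lem}\label{lem:lln}
If $\delta$ is smaller than a constant depending only on $d$ and $R$,
then:
\[
\P\left(\|Z_t-qX_{t-\delta}\|>\delta^\kappa\right)\leq\exp(-\delta^{-1/5}).
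\]
\end{lem}

\begin{proof}
For $f\in\cl$, apply Lemma \ref{lem:conc} to
$\xi(Y)=\int f(x)F(Y(x+\cdot))\,Y(dx)$. By translation invariance and
\eqref{eq:mean}, we have:
\[
|\Pi(\xi)-qX_{t-\delta}(f)|\leq R\int|x|\,p_\delta(x)\,dx
\leq R\sqrt{d\delta}.
\]
Let $\eta=\delta^{1/(6d)}$. For the uniform norm, $\cl$ has an $\eta$-net
with at most $\exp(C\delta^{-1/6}\log(1/\delta))$ elements. We use Lemma
\ref{lem:conc} for each of them, and once more with $\xi(Y)=Y(1)$ to get
$X_t(1)\leq R+1$. For small $\delta$, the total error probability is at
most $\exp(-\delta^{-1/5})$. Outside the exceptional event, we have:
\[
\|Z_t-qX_{t-\delta}\|\leq\delta^{1/4}+R\sqrt{d\delta}+(2R+1)\eta
\leq\delta^\kappa.\qedhere
\]
\end{proof}

For $\ep\in(0,1)$, we consider the grid
$T(\ep)=I_R\cap(2/R+\ep^{100d}\N)$, where $\N=\{0,1,\dots\}$. It has at
most $C\ep^{-100d}$ points. For $t\in I_R$, let $t_\ep$ be the largest
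point of $T(\ep)$ which is not larger than $t$.

\begin{cor}\label{cor:grid}
Almost surely on $\Omega_R$, for all small enough $\ep$, all $t\in I_R$
and all Borel sets $U$, we have $\|X_t-X_{t_\ep}\|\leq\ep^9$,
$S_t\subset(S_{t_\ep})^{\ep^2}$ and:
\begin{equation}\label{eq:grid}
X_t(U)\leq X_{t_\ep}(U^{\ep^2})+\ep^6,\qquad
X_{t_\ep}(U)\leq X_t(U^{\ep^2})+\ep^6.
\end{equation}
\end{cor}

\begin{proof}
Apply Lemma \ref{lem:lln} with $F=1$ to the dyadic intervals
$[t-\delta,t]$ contained in $[1/R,R+1]$. The Borel-Cantelli lemma, the
usual chaining and the continuity of $X$ show that, a.s.\ on $\Omega_R$,
$X$ is $\kappa$-H\"older on $I_R$ for $\|\cdot\|$. Since $100d\kappa=10$,
this gives the first claim. The second claim follows from (F2). For
\eqref{eq:grid}, use \eqref{eq:lip} with
$f=(1-\ep^{-2}\dist(\cdot,U))_+$.
\end{proof}

In Sections \ref{sec:plane} and \ref{sec:td}, $L$ is a large integer and
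we take:
\begin{equation}\label{eq:param}
\ep=\expp{-L},\qquad\sigma=(\ep/L)^2,\qquad\delta=L^{-16}.
\end{equation}
We then have $\ep^2+w(\sigma)\leq\ep/2$. By (F2) and Corollary
\ref{cor:grid}, a.s.\ on $\Omega_R$, for $L$ large enough and all
$t\in I_R$:
\begin{equation}\label{eq:cover}
S_t\subset\bigcup_i\bigcup_jB(x_i^j,\ep/2),
\end{equation}
where $i$ ranges over the families of age $\delta$ at time $t_\ep$, and
the $x_i^j$ are the ancestors of their sub-families of age $\sigma$.

\section{Upper density at all times}\label{sec:density}

In this section we prove the following result.

\begin{theo}\label{thm:density}
Let $d\geq 2$. Almost surely, for all $t>0$, we have $\Theta(X_t,x)=a_d$
for $X_t$-a.e.\ $x$.
\end{theo}

\subsection{Preliminary results}

Let $\ell_0$ be large enough so that $\exp(\ell^{1/20})\geq 2\ell$ for
$\ell\geq\ell_0$. We set:
\[
\ell_{n+1}=\exp(\ell_n^{1/20}),\qquad r_n=\expp{-\ell_n},\qquad
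\delta_n=\ell_{n+1}^{-10}.
\]
Since $\exp(-\delta_n^{-1/5})=\exp(-\ell_{n+1}^2)$, we have:
\begin{equation}\label{eq:sum1}
\sum_n{\rm Card}(T(r_{n+1}))\,\exp(-\delta_n^{-1/5})<+\infty.
\end{equation}
Since $r_{n-1}^{-2}\delta_n^\kappa=\exp(2\ell_{n-1}-\ell_n^{1/20}/d)$ and
$\ell_n^{1/20}/\ell_{n-1}$ tends to infinity, we also have:
\begin{equation}\label{eq:sum2}
\sum_nr_{n-1}^{-2}\,\delta_n^\kappa<+\infty.
\end{equation}

For $k\in\{1,2,3\}$, we consider the truncated densities:
\[
D_n^k(\nu,x)=\sup\left\{\frac{\nu(U)}{h(\rho)};\
r_{n+1}\leq\rho\leq kr_n,\ U\text{ compact},\ x\in U,\ |U|\leq\rho\right\}.
\]
They are upper semi-continuous in $(\nu,x)$, hence measurable. They are
non-decreasing and sub-additive in $\nu$, and for each $k$:
\begin{equation}\label{eq:limsup}
\Theta(\nu,x)=\limsup_{n\to\infty}D_n^k(\nu,x).
\end{equation}

Let $\ep=r_{n+1}$ with $n$ large, and let $k\in\{1,2\}$. Assume that
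$\nu(U)\leq\nu'(U^{\ep^2})+\ep^6$ for all compact sets $U$, and that
$|x-x'|\leq 2\ep^2$. Then:
\begin{equation}\label{eq:stab}
D_n^k(\nu,x)\leq(1+4\ep)^2D_n^{k+1}(\nu',x')+\ep^4.
\end{equation}
Indeed, if $(\rho,U)$ is admissible on the left-hand side, then
$U^{2\ep^2}$ contains $x'$ and has diameter at most
$(1+4\ep)\rho\leq(k+1)r_n$. It remains to use \eqref{eq:doubling} and
$h(\rho)\geq\ep^2$.

For $a>0$, let $Z_{n,t}^a$ and $q_n(a)$ be given by \eqref{eq:Zq} with
$\delta=\delta_n$ and $F(\nu)=\ind_{\{D_n^2(\nu,0)>a\}}$. Thus $Z^a_{n,t}$
is the part of $X_t$ made of the individuals at which their \emph{own}
family has truncated density larger than $a$. As $q_n(a)$ is
non-increasing in $a$, we can define a deterministic threshold:
\[
a_*=\inf\Big\{a>0;\ \sum_nq_n(a)<+\infty\Big\}\in[0,+\infty].
\]
We apply Lemma \ref{lem:lln} to this $F$ and to $F=1$. By \eqref{eq:sum1}
and the Borel-Cantelli lemma, for each $a>0$, a.s.\ on $\Omega_R$, we have
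for $n$ large enough:
\begin{equation}\label{eq:own}
\|Z_{n,s}^a-q_n(a)X_s\|\leq 2\delta_n^\kappa
\quad\text{for all }s\in T(r_{n+1}).
\end{equation}

The next lemma shows that the other families can be neglected.

\begin{lem}\label{lem:other}
Let $b>0$. Almost surely on $\Omega_R$, for $n$ large enough and all
$s\in T(r_{n+1})$, the families $(Y_i)$ of age $\delta_n$ at time $s$
satisfy:
\[
\sum_iY_i\left(\{x;\ D_n^2(X_s-Y_i,x)>b\}\right)\leq\ell_n^{-1/2}.
\]
\end{lem}

\begin{proof}
Set $O(\nu)=\{x;\ D_n^2(\nu,x)>b/2\}$ and $g_n=h(2r_n)/(2r_n)^d$. If
$x\in O(\nu)$, then $\nu(B(x,\rho))>bg_n\rho^d/2$ for some $\rho>0$. The
Hardy-Littlewood maximal inequality gives
$\Leb(O(\nu))\leq C\nu(1)/(bg_n)$.

Fix $s$, and apply Lemma \ref{lem:conc} to $\xi(v,Y)=Y(O(X^{<v}))$, where
$X^{<v}=\sum_{v_i<v}Y_i$. By \eqref{eq:mean} and \eqref{eq:heat}, we have
on $\Omega_R$:
\[
\int\Pi(dY)\,\xi(v,Y)=\int_{O(X^{<v})}X_{s-\delta_n}*p_{\delta_n}(x)\,dx
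\leq\frac{C\delta_n^{1-d/2}\log^3(1/\delta_n)}{b\,g_n}\cdot
\]
Recall that $\log(1/\delta_n)=10\ell_n^{1/20}$. For $n$ large, we have
$g_n\geq\ell_n$ if $d=2$, and $g_n\geq\expp{\ell_n}/2$ if $d\geq 3$. In
both cases the right-hand side is $o(\ell_n^{-1/2})$, and so is
$\delta_n^{1/4}$. Hence, for $n$ large:
\[
\P\Big(\Omega_R,\ \sum_iY_i(O(X^{<v_i}))>\ell_n^{-1/2}/2\Big)
\leq C\exp(-\delta_n^{-1/4}).
\]
By symmetry, the same bound holds with $X^{>v}=\sum_{v_i>v}Y_i$. Since
$X_s-Y_i=X^{<v_i}+X^{>v_i}$, the set in the statement is contained in
$O(X^{<v_i})\cup O(X^{>v_i})$. We conclude with \eqref{eq:sum1}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:density}}

We fix an outcome in $\Omega_R$ for which Corollary \ref{cor:grid} holds,
as well as \eqref{eq:own} and Lemma \ref{lem:other} for all rational
$a,b>0$. Let $t\in I_R$ be arbitrary, and set $s_n=t_{r_{n+1}}$. The next
two steps are deterministic, and show that $\Theta(X_t,\cdot)=a_*$
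$X_t$-a.e.

\subsubsection{Upper bound}
Assume that $a_*<+\infty$, and let $a>a_*$ and $b>0$ be rational. By
sub-additivity, \eqref{eq:own}, \eqref{eq:lip} and Lemma \ref{lem:other},
we have for $n$ large:
\[
X_{s_n}\big(D_n^2(X_{s_n},\cdot)>a+b\big)
\leq Z_{n,s_n}^a(1)+\ell_n^{-1/2}
\leq Rq_n(a)+4\delta_n^\kappa+\ell_n^{-1/2}.
\]
Set $A_n=\{D_n^1(X_t,\cdot)>a+2b\}$. By \eqref{eq:grid} and
\eqref{eq:stab}, for $n$ large, $D_n^2(X_{s_n},\cdot)>a+b$ on the closed
$r_{n+1}^2$-neighborhood of $A_n$. Using \eqref{eq:grid} again, we get:
\[
X_t(A_n)\leq Rq_n(a)+4\delta_n^\kappa+\ell_n^{-1/2}+r_{n+1}^6.
\]
This is summable. The Borel-Cantelli lemma for the measure $X_t$ and
\eqref{eq:limsup} give $\Theta(X_t,\cdot)\leq a+2b$ $X_t$-a.e. Then let
$a$ decrease to $a_*$ and $b$ to $0$.

\subsubsection{Lower bound}
Assume that $a_*>0$, and let $a\in(0,a_*)$ be rational. The series
$\sum_nq_n(a)$ diverges along the even integers or along the odd ones. In
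this step, $n$ and $n_0$ have the corresponding parity, and $n_0$ is
large. We set:
\[
E_n=\{D_n^2(X_{s_n},\cdot)>a\},\qquad
f_n=\min\big(1,\,r_{n+1}^{-2}\,\dist(\cdot,E_n)\big),
\]
with $f_n=1$ if $E_n$ is empty. As $D_n^2$ is non-decreasing in the
measure, $Z_{n,s_n}^a$ is carried by $E_n$. Therefore
$Z_{n,s_n}^a\leq(1-f_n)X_{s_n}$.

Define $G_{n_0}=1$ and $G_{n+2}=G_nf_n$ for $n\geq n_0$. The function
$G_n$ is $2r_{n-1}^{-2}$-Lipschitz, and $G_n(1-f_n)$ is
$2r_{n+1}^{-2}$-Lipschitz. Corollary \ref{cor:grid} and \eqref{eq:own}
give $\|X_t-X_{s_n}\|\leq r_{n+1}^9$ and
$\|Z^a_{n,s_n}-q_n(a)X_t\|\leq 3\delta_n^\kappa$. With \eqref{eq:lip}, we
obtain:
\begin{align*}
X_t(G_n)-X_t(G_{n+2})
&\geq X_{s_n}\big(G_n(1-f_n)\big)-4r_{n+1}^7\\
&\geq Z_{n,s_n}^a(G_n)-4r_{n+1}^7\\
&\geq q_n(a)X_t(G_n)-12\,r_{n-1}^{-2}\delta_n^\kappa-4r_{n+1}^7.
\end{align*}
Summing over $n$ and using \eqref{eq:sum2}, we get
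$\sum_nq_n(a)X_t(G_n)<+\infty$. The non-increasing sequence $X_t(G_n)$
must then tend to $0$. Hence $\prod_{n\geq n_0}f_n=0$ $X_t$-a.e., for
every large $n_0$. So $X_t$-a.e.\ $x$ satisfies $\dist(x,E_n)<r_{n+1}^2$
for infinitely many $n$. For such $n$, \eqref{eq:grid} and \eqref{eq:stab}
give:
\[
a<(1+4r_{n+1})^2D_n^3(X_t,x)+r_{n+1}^4.
\]
By \eqref{eq:limsup}, we get $\Theta(X_t,x)\geq a$. Then let $a$ increase
to $a_*$.

\subsubsection{Identification of the threshold}
Take $X_0\neq 0$ and work on the event $\{X_1\neq 0\}$, which has positive
probability. The set $A=\{x\in S_1;\ \Theta(X_1,x)=a_*\}$ carries $X_1$.
By \eqref{eq:main} at time $1$, we have $X_1(A)=a_d\ch(A)\in(0,+\infty)$.
Lemma \ref{lem:RT} then rules out both $a_*<a_d$ and $a_*>a_d$. \qed

\section{Hausdorff measure of the support}\label{sec:plane}

Theorem \ref{thm:density} gives no information on the $\ch$-measure of the
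$X_t$-null subsets of $S_t$. For $d\geq 3$ this is provided by (F1). In
the plane we need the following result.

\begin{theo}\label{thm:thin}
Let $d=2$. Almost surely, for all $t>0$, we have:
\[
\ch\big(\{x\in S_t;\ \Theta(X_t,x)=0\}\big)=0.
\]
\end{theo}

We assume that $d=2$ until the end of Section \ref{sec:proof-thin}.

\subsection{Preliminary results}

\begin{lem}\label{lem:tail}
There are constants $c_1,C_1\in(0,+\infty)$ such that, for all small $r$,
all integers $n\geq 2$, all $s\in[r^{3/2},r]$ and all $|y|\leq 2K\sqrt s$,
we have with $\ell=\log(1/r)$:
\[
\Q_{y,s}\big(Y(B(0,r))>c_1n\,r^2\ell\big)\geq\frac{\expp{-C_1n}}{\ell}\cdot
\]
\end{lem}

\begin{proof}
For a bounded $f\geq 0$, set $\varphi_n^f(s,y)=\Q_{y,s}[Y(f)^n]/(s\,n!)$.
Write \eqref{eq:u} for $\lambda f$ and expand in powers of $\lambda$. We
get $\varphi_1^f(s)=P_sf$ and, for $n\geq 2$:
\begin{equation}\label{eq:rec}
\varphi_n^f(s)=\sum_{k=1}^{n-1}\int_0^s
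P_{s-v}\big(\varphi_k^f(v)\,\varphi_{n-k}^f(v)\big)\,dv.
\end{equation}
We first take $f=p_{r^2}$ and set $\Lambda(s)=\log(1+s/r^2)$. We claim
that:
\begin{itemize}
\item[(i)] $\varphi_n^f(s)\leq(\Lambda(s)/2\pi)^{n-1}\,p_{s+r^2}$;
\item[(ii)] $\varphi_n^f(s)$ is a mixture of the functions $p_\alpha$,
$\alpha\in(0,s+r^2]$, with total weight at least
$(\Lambda(s)/4\pi)^{n-1}$.
\end{itemize}
Both are clear for $n=1$ and follow by induction from \eqref{eq:rec},
since $\Lambda'(v)=1/(v+r^2)$. For (i), use
$p_{v+r^2}^2\leq p_{v+r^2}\Lambda'(v)/2\pi$. For (ii), use:
\[
p_\alpha\,p_{\alpha'}=\frac{p_{\alpha\alpha'/(\alpha+\alpha')}}
{2\pi(\alpha+\alpha')}
\quad\text{and}\quad
\frac1{2\pi(\alpha+\alpha')}\geq\frac{\Lambda'(v)}{4\pi}
\quad\text{for }\alpha,\alpha'\leq v+r^2.
\]

Now let $g=r^{-2}\ind_{B(0,r)}$. We have $g\leq 11f$, and Jensen's
inequality gives $P_{r^2}g\geq\pi\expp{-1/2}f\geq f$. By \eqref{eq:rec}
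and induction, $\varphi_n^g(r^2+v)\geq\varphi_n^f(v)$ for all $v>0$. It
follows that:
\[
11^n\varphi^f_n(s)\geq\varphi_n^g(s)\geq P_{s/2}\,\varphi_n^g(s/2)
\geq P_{s/2}\,\varphi_n^f(s/2-r^2).
\]
For $s\in[r^{3/2},r]$ and $r$ small, we have $\Lambda(s)\leq 2\ell$ and
$\Lambda(s/2-r^2)\geq\ell/3$. By (ii), the last term above is a mixture of
the $p_\alpha$ with $\alpha\in[s/2,s]$, and these satisfy
$p_\alpha(y)\geq c/s$. Setting $\chi=Y(g)/\ell$, we get for all $n\geq 1$:
\[
c^nn!\leq\ell\,\Q_{y,s}[\chi^n]\leq C^nn!.
\]
By the Cauchy-Schwarz inequality, for $z>0$:
\[
c^nn!\leq Cz^{n-1}+\big(C^{2n}(2n)!\big)^{1/2}
\big(\ell\,\Q_{y,s}(\chi>z)\big)^{1/2}.
\]
Take $z=c_1n$, with $c_1$ small enough so that $Cz^{n-1}\leq c^nn!/2$ for
all $n\geq 2$. Since $(2n)!\leq 4^n(n!)^2$, we obtain
$\ell\,\Q_{y,s}(\chi>z)\geq(c/2C)^{2n}/4$.
\end{proof}

\subsection{A technical lemma}

We use the parameters \eqref{eq:param} and the notations of Section
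\ref{sec:palm}. Let $\ci$ be the set of powers of $2$ in $[\sqrt L,L/2]$.
For $L$ large, it has at least $(\log L)/2$ elements, and the largest one
exceeds $L/4$. For $m\in\ci$, we set:
\[
\rho_m=4^{-m}\geq\ep,\qquad J_m=\{2m,\dots,3m-1\}.
\]
The sets $J_m$ are disjoint. For $k\in J_m$ and $L$ large, we have
$[2^{-k-1},2^{-k}]\subset[\rho_m^{3/2},\rho_m]\subset[\ep^2,\delta]$.

Set $c_2=c_1/(4C_1)$. We say that the sub-family $j$ is \emph{thin} if:
\[
Y^{>j}(B(x^j,\rho_m))<c_2h(\rho_m)\quad\text{for all }m\in\ci.
\]
We charge to $j$ the set:
\[
V^j=B(x^j,\ep)\setminus\bigcup_{k<j}B(x^k,\ep).
\]
Thinness depends only on the right relatives of $j$, and $V^j-x^j$ only on
its left relatives.

\begin{lem}\label{lem:area}
For $L$ large enough and all $y\in\R^2$, we have:
\[
\Q_{y,\delta}\Big[\sum_{j\text{ \rm thin}}\Leb(V^j)\Big]
\leq\frac{C\delta}{L}\,\expp{-c\sqrt{\log L}}.
\]
\end{lem}

\begin{proof}
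Under $\P^*$, we write $V\subset B(0,\ep)$ for the translated set. Let
$\mathcal G$ be the event that, for every $m\in\ci$, at least $3m/4$
elements of $J_m$ are good for $W$. By Lemma \ref{lem:good}, we have
$\P^*(\mathcal G^c)\leq 2\expp{-\sqrt L}$. Since
$\Leb(V)\leq\pi L^2\sigma$, this gives:
\begin{equation}\label{eq:area1}
\sigma^{-1}\E^*[\Leb(V)\ind_{\mathcal G^c}]\leq 2\pi L^2\expp{-\sqrt L}.
\end{equation}

The sets $V^j$ are disjoint, so that:
\[
\sum_j\int_{V^j}Y^{>j}(B(z,\ep))\,dz\leq\pi\ep^2\,Y(1).
\]
We take expectations and use Lemma \ref{lem:palm}. Given $W$, the right
relatives are independent of $V$, so we can integrate them out with
\eqref{eq:mean}. We get:
\[
\sigma^{-1}\E^*\Big[\int_Vdz\int_\sigma^\delta
P_s\ind_{B(z,\ep)}(W(s))\,ds\Big]\leq\pi\ep^2.
\]
If $k\in J_m$ is good and $s\in[2^{-k-1},2^{-k}]$, then
$|W(s)|\leq 2K\sqrt s$ and $\ep\leq\sqrt s$. Thus
$P_s\ind_{B(z,\ep)}(W(s))\geq c\ep^2/s$ for $|z|\leq\ep$. On $\mathcal G$
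there are at least $3L/16$ such values of $k$, and the integral in $s$ is
at least $c\ep^2L$. Therefore:
\begin{equation}\label{eq:area2}
\sigma^{-1}\E^*[\Leb(V)\ind_{\mathcal G}]\leq C/L.
\end{equation}

Finally, take $n=\lfloor(\log\log L)/(2C_1)\rfloor$. Since
$\log(1/\rho_m)\leq L$, we have for $L$ large that $n\geq 2$ and
$c_1n\rho_m^2\log(1/\rho_m)\geq c_2h(\rho_m)$ for all $m\in\ci$. Consider
the right relatives for which there are $m\in\ci$ and a good $k\in J_m$
such that the age of the relative lies in $(2^{-k-1},2^{-k})$ and its mass
in $B(0,\rho_m)$ is at least $c_2h(\rho_m)$. Given $W$, their number is
Poisson. By Lemma \ref{lem:tail}, on $\mathcal G$ its mean is at least:
\[
\sum_{m\in\ci}\frac{3m}4\,\log(2)\,\frac{\expp{-C_1n}}{m\log 4}
\geq\frac3{16}\sqrt{\log L}.
\]
A thin sub-family has no such relative. So, on $\mathcal G$, we have
$\P^*(\text{thin}\,|\,W)\leq\exp(-\frac3{16}\sqrt{\log L})$. Given $W$,
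thinness is independent of $V$. The result now follows from
\eqref{eq:area1}, \eqref{eq:area2} and Lemma \ref{lem:palm}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:thin}}\label{sec:proof-thin}

For $s\in T(\ep)$, let $\mathcal V_s$ be the union of the sets $V^j$ over
the thin sub-families of all the families of age $\delta$ at time $s$. We
apply Lemma \ref{lem:conc} to:
\[
\xi(Y)=\frac1{\pi L^2}\sum_{j\text{ thin}}\Leb(V^j)\leq\sigma N.
\]
Here $\delta^{1/4}=L^{-4}$, and $T(\ep)$ has at most $C\expp{100dL}$
points. By Lemma \ref{lem:area} and the Borel-Cantelli lemma, a.s.\ on
$\Omega_R$, for $L$ large enough:
\begin{equation}\label{eq:Vs}
\max_{s\in T(\ep)}\Leb(\mathcal V_s)
\leq\frac CL\,\expp{-c\sqrt{\log L}}+\frac\pi{L^2}\cdot
\end{equation}
We fix an outcome for which \eqref{eq:grid}, \eqref{eq:cover} and
\eqref{eq:Vs} hold for $L$ large. Let $t\in I_R$. By \eqref{eq:doubling},
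the set $\{x\in S_t;\ \Theta(X_t,x)=0\}$ is contained in the union, over
small rational $\eta>0$, of the sets:
\[
A_\eta=\{x\in S_t;\ X_t(B(x,r))\leq c_2h(r)/10\text{ for all }r\leq\eta\}.
\]

Fix $\eta$, take $L$ large and set $s=t_\ep$. Let $x\in A_\eta$ and
$z\in B(x,\ep/2)$. By \eqref{eq:cover}, some family $Y$ at time $s$ has a
sub-family whose ancestor is within distance $\ep$ of $z$. Let $j$ be the
leftmost such sub-family of $Y$. Then $z\in V^j$ and
$|x^j-x|\leq 3\ep/2$. By \eqref{eq:grid} and \eqref{eq:doubling}, for all
$m\in\ci$:
\[
Y^{>j}(B(x^j,\rho_m))\leq X_t(B(x,3\rho_m))+\ep^6
\leq\frac9{10}\,c_2h(\rho_m)+\ep^6<c_2h(\rho_m).
\]
So $j$ is thin. This proves that $B(x,\ep/2)\subset\mathcal V_s$ for all
$x\in A_\eta$.

Considering a maximal $\ep$-separated subset of $A_\eta$, we can therefore
cover $A_\eta$ by at most $C\ep^{-2}\Leb(\mathcal V_s)$ balls of radius
$\ep$. We have $h(2\ep)\leq 4\ep^2L\log\log L$. By \eqref{eq:Vs}, the sum
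of the gauges of these balls is at most:
\[
C\big(\expp{-c\sqrt{\log L}}+L^{-1}\big)\log\log L.
\]
This tends to $0$ as $L$ goes to infinity, and so $\ch(A_\eta)=0$. \qed

\subsection{Proof of Theorems \ref{theoA} and \ref{theoB}}

We go back to $d\geq 2$.

\begin{proof}[Proof of Theorem \ref{theoA}]
Almost surely, for all $t>0$, every Borel set $A\subset S_t$ with
$X_t(A)=0$ satisfies $\ch(A)=0$. For $d\geq 3$, this follows from (F1).
For $d=2$, the sets $A\cap\{\Theta(X_t,\cdot)\geq 1/k\}$, $k\geq 1$, are
$\ch$-null by Lemma \ref{lem:RT}, and the rest of $A$ is $\ch$-null by
Theorem \ref{thm:thin}. By Theorem \ref{thm:density}, the set
$\{x\in S_t;\ \Theta(X_t,x)=a_d\}$ thus carries both $X_t$ and
$\ch(\cdot\cap S_t)$. On this set $X_t=a_d\ch$ by Lemma \ref{lem:RT}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theoB}]
For a compact set $A$, set $\Phi(A)=a_d\ch(\cdot\cap A)$ if $\ch(A)$ is
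finite, and $\Phi(A)=0$ otherwise. Let $F$ be a closed set and $r>0$. The
infimum of $\sum_kh(|U_k|)$ over the finite coverings of $A\cap F$ by open
sets of diameter less than $r$ is upper semi-continuous in $A$ for the
Hausdorff distance. It increases to $\ch(A\cap F)$ as $r\downarrow 0$.
Hence $\Phi$ is Borel. By Theorem \ref{theoA}, a.s.\ $X_t=\Phi(S_t)$ for
all $t>0$.

Let $\tau$ be a stopping time of $X$ with values in $(0,+\infty)$. Then
a.s.\ $X_\tau=\Phi(S_\tau)$. By the strong Markov property of $X$,
conditionally on the past up to time $\tau$, the process
$(S_{\tau+t},t\geq 0)$ is distributed as the support of a super-Brownian
motion started from $\Phi(S_\tau)$. This law depends only on $S_\tau$.
\end{proof}

\begin{rem}
If $\ch$ is defined with coverings by balls only, the proofs are
unchanged, provided the sets $U$ in the definitions of $\Theta$ and
$D_n^k$ are taken to be closed balls.
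\end{rem}

\section{Total disconnectedness of the support ($d\geq 4$)}\label{sec:td}

We keep the parameters \eqref{eq:param}. We say that two families $Y$ and
$\tilde Y$ of age $\delta$ are \emph{close} if they have sub-families
whose ancestors satisfy $|x^j-\tilde x^{l}|\leq\ep$. The following
estimate is proved at the end of the section.

\begin{lem}\label{lem:close}
Let $d\geq 4$. For $L$ large enough and all $y,\tilde y\in\R^d$, two
independent families with laws $\Q_{y,\delta}$ and $\Q_{\tilde y,\delta}$
are close with probability at most $C/L$.
\end{lem}

\begin{proof}[Proof of Theorem \ref{theoC}]
A \emph{chain} at time $s$ is a sequence of $2L$ distinct families of age
$\delta$ at time $s$ such that any two consecutive ones are close and have
their ancestors at time $s-\delta$ within distance $3w(\delta)$. If
$X_{s-\delta}\in\cm_R$, then
$\delta^{-1}X_{s-\delta}(B(y,3w(\delta)))\leq C\log^4L$ for all $y$.

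We bound the expected number of chains with Proposition
\ref{prop:cluster} and the multivariate Mecke formula. We keep all the
constraints on the ancestors at time $s-\delta$, but we require closeness
only for the $L$ disjoint pairs of ranks $(2k-1,2k)$. By Lemma
\ref{lem:close}, for $L$ large and $s\in T(\ep)$:
\[
\P(\Omega_R,\text{ there is a chain at time }s)
\leq\frac R\delta\,(C\log^4L)^{2L-1}\Big(\frac CL\Big)^L\leq L^{-L/2}.
\]
Since $T(\ep)$ has at most $C\expp{100dL}$ points, a.s.\ on $\Omega_R$,
for $L$ large enough there is no chain at any time of $T(\ep)$.

Assume now that, for some $t\in I_R$, the set $S_t$ has a connected subset
containing two points $x\neq x'$. For each family $i$ at time $t_\ep$,
with ancestor $y_i$, set $A_i=\bigcup_jB(x_i^j,\ep/2)$. For $L$ large,
these finitely many closed sets cover $S_t$ by \eqref{eq:cover}, and
$A_i\subset B(y_i,w(\delta)+\ep/2)$ by (F2). By connectedness, there are
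distinct indices $i_1,\dots,i_n$ such that $x\in A_{i_1}$,
$x'\in A_{i_n}$ and $A_{i_k}\cap A_{i_{k+1}}\neq\emptyset$ for all $k<n$.
Consecutive families are then close, and their ancestors are within
distance $2w(\delta)+\ep\leq 3w(\delta)$. Moreover
$n\geq|x-x'|/(3w(\delta))$, which exceeds $2L$ for $L$ large. This gives a
chain at time $t_\ep$ for all large $L$, a contradiction.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:close}]
Projecting on the first four coordinates, we can assume that $d=4$.
Consider the random function $\phi=\tilde Y*p_{\ep^2}$. By
\eqref{eq:mean}, we have:
\[
\E[Y(\phi)]=\delta^2p_{2\delta+\ep^2}(y-\tilde y)\leq 1.
\]
For each sub-family $j$ of $Y$, set:
\[
\Gamma^j=\int_\sigma^\delta P_s\phi\big(x^j+W^j(s)\big)\,ds.
\]
When the families are close, let $j_*$ be the smallest $j$ such that $x^j$
is within distance $\ep$ of some $\tilde x^l$. Given $\tilde Y$, the event
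$\{j=j_*\}$ depends only on $x^j$ and on the left relatives of $j$. We
apply Lemma \ref{lem:palm} to $Y$ and integrate out the right relatives
with \eqref{eq:mean}. This gives:
\[
\E\Big[\sum_j\ind_{\{j=j_*\}}\Gamma^j\Big]
=\E\Big[\sum_j\ind_{\{j=j_*\}}Y^{>j}(\phi)\Big]\leq 1.
\]
So, for any $c_3>0$, the probability that the families are close and
$\Gamma^{j_*}\geq c_3L$ is at most $1/(c_3L)$. It remains to bound the
expected number of pairs $(j,l)$ with $|x^j-\tilde x^l|\leq\ep$ and
$\Gamma^j<c_3L$. By Lemma \ref{lem:palm} applied to both families, it is
equal to:
\begin{equation}\label{eq:pairs}
(\delta/\sigma)^2\ \P^{**}\big(|x-\tilde x|\leq\ep,\ \Gamma<c_3L\big),
\end{equation}
where $\P^{**}$ is the law of two independent families, each with a
distinguished sub-family, whose ancestral lines and relatives are as
described in that lemma.

Choose $c_0>0$ such that $\Q_{0,1}(Y(B(0,1))\geq c_0)\geq c_0$. For
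$k\in\{L,\dots,2L-1\}$ and $L$ large, the interval
$(2^{-k-1},2^{-k})$ is contained in $[\ep^2,\delta/2]$. We say that $k$ is
\emph{useful} if it is good for both $W$ and $\tilde W$, and if the second
family has a right relative, of some age $v\in(2^{-k-1},2^{-k})$, which
gives mass at least $c_0v$ to $B(\tilde W(v),\sqrt v)$. Let $M$ be the
number of useful integers.

By Lemma \ref{lem:good}, with probability at least $1-2\expp{-L}$, at
least $L/2$ values of $k$ are good for both paths. Given the paths, the
events that the required relative exists are independent in $k$. By
scaling, each of them has probability at least $1-2^{-c_0}$. Hoeffding's
inequality then gives a constant $c_4>0$ such that
$\P^{**}(M<c_4L)\leq C\expp{-cL}$.

Assume that $|x-\tilde x|\leq\ep$ and that $k$ is useful, and let
$s\in(2^{-k-1},2^{-k})$. The measure $\tilde Y$ gives mass at least
$c_02^{-k-1}$ to the ball with center $x+W(s)$ and radius
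$(2K+2)2^{-k/2}$. Since $2^{-k-1}\leq s+\ep^2\leq 2^{-k+1}$ and $d=4$, we
get:
\[
P_s\phi(x+W(s))=\tilde Y*p_{s+\ep^2}(x+W(s))\geq c\,2^k.
\]
Integrating over $s$ and summing over $k$, we obtain $\Gamma\geq cM$ on
$\{|x-\tilde x|\leq\ep\}$. We choose $c_3$ so that, on this event,
$\Gamma<c_3L$ implies $M<c_4L$.

Finally, we have $x=y-W(\delta)$, and the increment
$W(\delta)-W(\delta/2)$ is independent of $(M,W(\delta/2),\tilde x)$. So
$\P^{**}(|x-\tilde x|\leq\ep\,|\,M)\leq C\ep^4/\delta^2$. The quantity
\eqref{eq:pairs} is therefore at most
$C\ep^4\sigma^{-2}\expp{-cL}=CL^4\expp{-cL}$, which completes the proof.
\end{proof}

\end{document}
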